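\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\conv}{\mathrm{conv}}

\begin{document}

\title{The $d$-dimensional cube has triangulations\\ without flips when $d\geq13$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\geq13$, a triangulation of the vertex set of the $d$-dimensional cube is constructed in which no flip is possible. The construction provides $2^{\Omega(3^d/d)}$ such triangulations, all flag and unimodular. Each of them gives an isolated reduced point of the toric Hilbert scheme of the cube.
\end{abstract}

\section{Introduction}
\label{se.1}

Up to dimension $3$, the triangulations of the vertex set of a cube are all regular, and they are therefore connected by flips \cite{DRS10,GKZ94}. Non-regular triangulations appear in dimension $4$ \cite{deL96}. Pournin proved that the flip-graph of the $4$-dimensional cube is connected nonetheless, which allowed him to count the triangulations of that cube by exploring the graph \cite{Pou13}. This raises the question of how badly flips can fail to connect the triangulations of higher-dimensional cubes.

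The worst possible failure is a triangulation that admits no flip at all. Santos found one in a specially designed $6$-dimensional configuration of $324$ points \cite{San00a}. Disconnected flip-graphs have since been obtained for smaller or more natural configurations: $50$ points in dimension $5$ \cite{San05}, the product of a $4$-dimensional simplex with a large simplex \cite{Liu18}, and very recently $31$ and $24$ points in dimension $4$ \cite{FS26a,FS26b}. These later constructions exhibit a set of triangulations that flips cannot leave, but not a triangulation without flips.

The main result of this paper is that the flip-graph of $\{0,1\}^d$ has isolated vertices for every $d\geq13$. In particular, this graph is disconnected. More generally, the product of $[0,1]^{12}$ with any order polytope of positive dimension has a triangulation without flips. The triangulations obtained are flag and unimodular, and they are numerous. There are $2^{\Omega(3^d/d)}$ of them for $\{0,1\}^d$, which has at most $2^{d3^d}$ flag triangulations altogether. Their Stanley--Reisner ideals are isolated reduced points of the toric Hilbert scheme of the Segre embedding of $(\mathbb{P}^1)^d$. The construction is explicit and no step of the proof relies on a computer.

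Two ingredients are due to Santos. The first is the way of multiplying two triangulations whose edges carry locally acyclic orientations, which underlies his $6$-dimensional example \cite{San00a}. The second is an orientation of a $3$-dimensional sphere with $15$ vertices in which no single edge can be reversed \cite[Theorem 10]{San00b}; it is also the starting point of \cite{FS26a}. Here, the flips of a product of flag unimodular triangulations are first shown to be of only three kinds. A twisted triangulation of $\{0,1\}^4$ is then built, whose square carries an analogue of Santos' orientation on all of its edges. This square still has flips. Multiplying it by a third factor replaces them with flips of another kind, and multiplying by a last copy of $\{0,1\}^4$ removes those. The smallest dimension reached in this way is $4+4+1+4=13$.

Definitions are recalled in section \ref{se.2}. Section \ref{se.3} expresses flips in terms of the graph of a triangulation and introduces orientations. The flips of a product are described in section \ref{se.4}. The triangulations of $\{0,1\}^4$ and $\{0,1\}^8$ needed for the construction are given in section \ref{se.5}. They are assembled in section \ref{se.6}, where the main result and its consequences are proven.

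\section{Preliminary definitions}
\label{se.2}

Throughout, a {\it point configuration} is a subset $\mathcal{A}$ of $\{0,1\}^n$ whose affine hull is $\mathbb{R}^n$, with $n\geq1$. The points of $\{0,1\}^n$ are identified with the subsets of $\{1,\ldots,n\}$ when convenient. A {\it triangulation} of $\mathcal{A}$ is a set $T$ of affinely independent subsets of $\mathcal{A}$, called {\it faces}, whose convex hulls form a simplicial complex that covers $\conv(\mathcal{A})$. As $\mathcal{A}$ is in convex position, each of its points is a vertex of $T$. Two distinct points are {\it adjacent}, or {\it neighbors}, when they form an edge of $T$.

The triangulation $T$ is {\it flag} if every set of pairwise adjacent points is a face. It is {\it unimodular} if each of its maximal faces is an affine basis of the lattice $\mathbb{Z}^n$.

A {\it circuit} is a minimal affinely dependent subset $Z$ of $\mathcal{A}$. The signs of the coefficients in its affine dependence split $Z$ into two parts $Z^-$ and $Z^+$. The convex hulls of these parts have intersecting relative interiors, so no triangulation contains both. The two ways to triangulate $Z$ are
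$$
\tau^-=\{t\subset Z:Z^+\not\subset t\}\quad\mbox{and}\quad\tau^+=\{t\subset Z:Z^-\not\subset t\}.
$$

The {\it link} of a face $t$ of $T$ is the set of the faces $s$ disjoint from $t$ such that $s\cup t\in T$. The circuit $Z$ is {\it flippable} in $T$ if, possibly after exchanging $Z^-$ and $Z^+$, the set $\tau^-$ is contained in $T$ and all its maximal faces have the same link $\lambda$ in $T$. Replacing the faces $s\cup t$ with $(s,t)\in\lambda\times\tau^-$ by the sets $s\cup t$ with $(s,t)\in\lambda\times\tau^+$ then results in another triangulation of $\mathcal{A}$ \cite{DRS10,San00a}. This replacement is a {\it flip}. The {\it flip-graph} of $\mathcal{A}$ has one vertex for each triangulation of $\mathcal{A}$, and an edge between any two triangulations related by a flip.

\section{First properties of flag unimodular triangulations}
\label{se.3}

Let $T$ be a flag unimodular triangulation. Consider four distinct vertices $u$, $v$, $p$, and $q$ of $T$ such that $u$ is adjacent to $v$ and
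$$
u+v=p+q.
$$
They form a {\it parallelogram} of $T$, denoted by $(u,v\,|\,p,q)$, whose {\it diagonal} is the edge $\{u,v\}$. The points $p$ and $q$ cannot be adjacent, since two edges of $T$ never share their midpoint. The parallelogram will be called {\it free} when the following two conditions hold:
\begin{itemize}
\item $p$ and $q$ are common neighbors of $u$ and $v$,
\item every other common neighbor of $u$ and $v$ is adjacent to both $p$ and $q$.
\end{itemize}

The following standard observation shows that, in order to rule out flips, it is enough to rule out free parallelograms.

\begin{lemma}\label{lem.1}
A circuit that is flippable in a flag unimodular triangulation $T$ is the vertex set of a free parallelogram of $T$.
\end{lemma}
\begin{proof}
Let $Z$ be such a circuit, with $\tau^-\subset T$ and common link $\lambda$. The set $Z^+$ is not a face of $T$, but its proper subsets are. As $T$ is flag and uses every point, $Z^+$ has exactly two elements $p$ and $q$. The affine dependence of $Z$ can be written as
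$$
q=-\beta p+\sum_{w\in Z^-}\alpha_ww,
$$
where $\beta$ and all the $\alpha_w$ are positive. Since $Z\setminus\{q\}$ is a face of $T$, it is part of an affine basis of the lattice, and these coefficients are integers. Exchanging $p$ and $q$ shows that $1/\beta$ is an integer as well. Hence $\beta=1$ and the $\alpha_w$ sum to $2$. The midpoint of $p$ and $q$ is not a lattice point, so $Z^-$ consists of two points $u$ and $v$ such that $u+v=p+q$. Both $\{u,v,p\}$ and $\{u,v,q\}$ belong to $\tau^-$, and therefore to $T$.

Let $w$ be a common neighbor of $u$ and $v$ other than $p$ and $q$. Then $\{u,v,w\}$ is a face of $T$. The flip introduces the edge $\{p,q\}$, so it must remove this face. It follows that $\{w\}\in\lambda$, and $w$ is adjacent to $p$ and to $q$.
\end{proof}

Consider a poset on $\{1,\ldots,k\}$, with $k\geq1$. Its order ideals, seen as points of $\{0,1\}^k$, are the vertices of its {\it order polytope}. The chains of ideals, ordered by inclusion, form a flag unimodular triangulation of these points \cite{Sta86}, referred to below as the {\it chain triangulation}. When the poset is an antichain, the order polytope is $[0,1]^k$.

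\begin{lemma}\label{lem.2}
If $(u,v\,|\,p,q)$ is a free parallelogram of a chain triangulation and $u\subset v$, then $|p|=|q|=|u|+1$ and $|v|=|u|+2$.
\end{lemma}
\begin{proof}
Since $u+v=p+q$, one has $p\cap q=u$ and $p\cup q=v$. If $|p|\geq|u|+2$, some ideal $w$ lies strictly between $u$ and $p$. It is a common neighbor of $u$ and $v$. As $w\cap q=u$, it is not comparable with $q$, and the parallelogram is not free. Hence $|p|=|u|+1$. The same holds for $q$, and the result follows.
\end{proof}

An {\it orientation} of a flag unimodular triangulation is a choice of a direction for each edge such that no triangle is a directed cycle. Equivalently, the directions order every face linearly. These are the locally acyclic orientations of \cite{San00a,San00b}. From now on, an {\it oriented triangulation} is a flag unimodular triangulation together with an orientation. The notation $u\to v$ means that $\{u,v\}$ is an edge directed from $u$ to $v$, and $u\preceq v$ means that $u=v$ or $u\to v$. A {\it source} is a vertex without an incoming edge, and a {\it sink} is a vertex without an outgoing edge. Directed cycles of length at least $4$ are allowed, so sources and sinks need not exist.

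Reversing every edge of an orientation results in an orientation. So does turning a vertex into a source, or into a sink, by redirecting the edges that contain it.

Consider an edge $u\to v$ and a common neighbor $w$ of $u$ and $v$. Exactly one of the following holds:
\begin{itemize}
\item $w\to u$ and $w\to v$, in which case $w$ {\it precedes} the edge,
\item $u\to w$ and $w\to v$, in which case $w$ {\it splits} the edge,
\item $u\to w$ and $v\to w$, in which case $w$ {\it follows} the edge.
\end{itemize}

An edge is {\it reversible} when no vertex splits it, and {\it extendable} when some vertex precedes it or follows it. As in \cite{San00b}, an orientation without reversible edges is called {\it rigid}. Finally, a free parallelogram $(u,v\,|\,p,q)$ is {\it forward} if at least one of $p$ and $q$ follows its diagonal, and {\it backward} if at least one of them precedes its diagonal. It may be both, or neither.

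\section{Flips in the product of two triangulations}
\label{se.4}

Let $T$ and $T'$ be oriented triangulations of two point configurations $\mathcal{A}$ and $\mathcal{A}'$. Declare two distinct points $(x,y)$ and $(x',y')$ of $\mathcal{A}\times\mathcal{A}'$ adjacent when
$$
(x\preceq x'\mbox{ and }y\preceq y')\quad\mbox{or}\quad(x'\preceq x\mbox{ and }y'\preceq y).
$$
The sets of pairwise adjacent points form the {\it product} $T\times T'$. Note that it depends on the orientations of the two factors.

\begin{proposition}\label{pr.1}
The product $T\times T'$ is a flag unimodular triangulation of $\mathcal{A}\times\mathcal{A}'$.
\end{proposition}
\begin{proof}
Since $T$ and $T'$ are flag, the elements of $T\times T'$ are the chains in the posets $s\times t$, where $s\in T$ and $t\in T'$ are linearly ordered by the orientations. The chains of $s\times t$ form the staircase triangulation of $\conv(s)\times\conv(t)$ (see \cite[Section 6.2]{DRS10}). These products of simplices subdivide $\conv(\mathcal{A}\times\mathcal{A}')$, and their staircase triangulations agree on common faces. Hence $T\times T'$ is a triangulation, and it is flag by definition. If $s$ and $t$ are maximal, the differences between consecutive points of a maximal chain in $s\times t$ are those of $s$ together with those of $t$. They form a basis of the lattice, which proves unimodularity.
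\end{proof}

A product can be oriented as follows. Choose any orientation of one factor, and use it to direct the edges whose endpoints project to distinct vertices of that factor. The remaining edges lie in copies of the other factor, and each of these copies can be given an arbitrary orientation. A directed triangle would have to lie in a single copy, so the result is an orientation. Such orientations are called {\it lexicographic}. The orientations chosen here need not be the ones that were used to form the product.

The next theorem locates the free parallelograms of a product.

\begin{theorem}\label{thm.1}
Let $T$ and $T'$ be oriented triangulations. Up to exchanging the two factors, every free parallelogram of $T\times T'$ is of one of the following kinds:
\begin{itemize}
\item[i.] $\bigl((u,y),(v,y')\,|\,(u,y'),(v,y)\bigr)$, where $u\to v$ is a reversible edge of $T$ and $y\to y'$ is a reversible edge of $T'$;
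\item[ii.] $\Pi\times\{y\}$, where $\Pi$ is a free parallelogram of $T$, the vertex $y$ is a sink of $T'$ if $\Pi$ is forward, and $y$ is a source of $T'$ if $\Pi$ is backward;
\item[iii.] $\bigl((u,y),(v,y')\,|\,(p,y),(q,y')\bigr)$, where $(u,v\,|\,p,q)$ is a free parallelogram of $T$ such that $p\to u\to v\to q$, and $y\to y'$ is an edge of $T'$ that is not extendable.
\end{itemize}
\end{theorem}
\begin{proof}
Let $(U,V\,|\,P,Q)$ be a free parallelogram of $T\times T'$. Write $U=(u,y)$ and $V=(v,y')$, where one can assume that $u\preceq v$ and $y\preceq y'$. Further write $P=(p,s)$ and $Q=(q,t)$. The vectors $u$, $v$, $p$, and $q$ have their coordinates in $\{0,1\}$ and satisfy $u+v=p+q$. Hence, either $\{p,q\}=\{u,v\}$ or these four points are distinct. The same alternative holds for $y$, $y'$, $s$, and $t$.

First assume that $\{p,q\}=\{u,v\}$ and $\{s,t\}=\{y,y'\}$. Since $U$, $V$, $P$, and $Q$ are distinct, $u\neq v$, $y\neq y'$, and $\{P,Q\}=\{(u,y'),(v,y)\}$. If a vertex $w$ splits $u\to v$, then $(w,y)$ is a common neighbor of $U$ and $V$, other than $P$ and $Q$, that is not adjacent to $(u,y')$. This is impossible, so $u\to v$ is reversible. By symmetry $y\to y'$ is reversible too, and the parallelogram is of the first kind.

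Otherwise, exchanging the factors if needed, $u$, $v$, $p$, and $q$ are distinct. Then $\Pi=(u,v\,|\,p,q)$ is a parallelogram of $T$, and $p$ and $q$ are common neighbors of $u$ and $v$. Given any common neighbor $w$ of $u$ and $v$, call a {\it lift} of $w$ a common neighbor of $U$ and $V$ of the form $(w,r)$. By the definition of the product, $(w,r)$ is a lift of $w$ exactly when
\begin{equation}\label{eq.1}
\left\{
\begin{array}{ll}
r\preceq y\mbox{ and }r\preceq y' & \mbox{if $w$ precedes $u\to v$,}\\
y\preceq r\mbox{ and }r\preceq y' & \mbox{if $w$ splits $u\to v$,}\\
y\preceq r\mbox{ and }y'\preceq r & \mbox{if $w$ follows $u\to v$.}
\end{array}
\right.
\end{equation}
In particular, $(w,y)$ is a lift in the first two cases and $(w,y')$ is a lift in the last two.

If $w$ is distinct from $p$ and $q$, its lifts are adjacent to $P$ and $Q$, so $w$ is adjacent to $p$ and $q$. This shows that $\Pi$ is free. Moreover, as $p$ and $q$ are distinct and not adjacent, a lift of $p$ is neither equal nor adjacent to $Q$. It follows that $P$ is the only lift of $p$. Similarly, $Q$ is the only lift of $q$.

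Assume that $y=y'$. Then $P=(p,y)$ and $Q=(q,y)$. If $\Pi$ is forward then, by (\ref{eq.1}), an edge $y\to r$ would provide a second lift of $p$ or of $q$. Hence $y$ is a sink. In the same way, $y$ is a source if $\Pi$ is backward. The parallelogram is of the second kind.

Now assume that $y\neq y'$. A vertex that splits $u\to v$ has at least two lifts, so neither $p$ nor $q$ splits this edge. Since $s+t=y+y'$, they cannot both precede it or both follow it. One can therefore assume that $p$ precedes it and that $q$ follows it, so that $P=(p,y)$ and $Q=(q,y')$. By (\ref{eq.1}), a vertex that precedes $y\to y'$ would provide a second lift of $p$, and a vertex that follows $y\to y'$ would provide a second lift of $q$. Hence this edge is not extendable, and the parallelogram is of the third kind.
\end{proof}

\begin{corollary}\label{cor.1}
Let $M$ and $D$ be two oriented triangulations such that:
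\begin{itemize}
\item[i.] $M$ is rigid and has no sink, and each of its free parallelograms is forward or backward;
\item[ii.] $D$ has no source and no sink, all its edges are extendable, and each of its free parallelograms is forward and not backward.
\end{itemize}
Then $M\times D$ has no free parallelogram.
\end{corollary}
\begin{proof}
The first kind in theorem \ref{thm.1} is excluded because $M$ is rigid. A free parallelogram of $M$ cannot give rise to the second kind, as $D$ has no source or sink, nor to the third, as the edges of $D$ are extendable. A free parallelogram of $D$ cannot give rise to the second kind, as it is forward and $M$ has no sink, nor to the third, as it is not backward.
\end{proof}

\section{Oriented triangulations of $\{0,1\}^4$ and of $\{0,1\}^8$}
\label{se.5}

Consider the chain triangulation of $\{0,1\}^3$. Its vertices $\emptyset$ and $123$, called the {\it poles}, are adjacent to every other vertex. The six remaining vertices induce a hexagon. Two orientations of this triangulation will be used. In both, the edges between a pole and the hexagon are directed away from the pole. In the first one, denoted by $H^+$, the remaining edges are
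$$
\emptyset\to123\quad\mbox{and}\quad1\to12\to2\to23\to3\to13\to1.
$$
The second one, denoted by $H^-$, is obtained by reversing these seven edges. Every triangle contains a pole, and none of them is a directed cycle.

\begin{proposition}\label{pr.2}
In both $H^+$ and $H^-$, there is no sink, every edge is extendable, and every free parallelogram is forward and not backward. In addition, each reversible edge of $H^-$ has the opposite direction in $H^+$.
\end{proposition}
\begin{proof}
Every vertex has an edge directed to a vertex of the hexagon. The edge between the poles is followed by the vertices of the hexagon, and the edges of the hexagon are preceded by the poles. An edge from a pole to a vertex $h$ of the hexagon is split by the predecessor of $h$ along the hexagon, and followed by its successor. Hence all the edges are extendable, and only the seven edges on which $H^+$ and $H^-$ differ can be reversible. By lemma \ref{lem.2}, a free parallelogram is a square face of the cube. Its diagonal joins a pole to a vertex $h$ of the hexagon, and its other two vertices are the predecessor and the successor of $h$. It is therefore forward and not backward.
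\end{proof}

Let $I$ be the triangulation of $\{0,1\}$, oriented by $0\to1$. The product $H^-\times I$ is a triangulation of $\{0,1\}^4$. Denote its vertex $(h,i)$ by $h_i$, so that $h_0$ is adjacent to $g_1$ if and only if $h\preceq g$ in $H^-$. Let $D$ be this triangulation, with the following lexicographic orientation:
$$
\left\{
\begin{array}{ll}
h_0\to g_1 & \mbox{whenever these vertices are adjacent,}\\
h_1\to g_1\mbox{ and }g_0\to h_0 & \mbox{whenever $h\to g$ in $H^+$.}
\end{array}
\right.
$$
Thus, the edges of $D$ are defined using $H^-$, but they are directed using $H^+$.

Call $c$ the vertex $(123,0)$ of $D$, and $R$ the set of the fifteen other vertices. Since $123\preceq g$ in $H^-$ for all $g$, the vertex $c$ is adjacent to every vertex of $R$. Denote by $D^*$ the oriented triangulation obtained from $D$ by turning $c$ into a source.

\begin{lemma}\label{lem.3}
The following statements hold:
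\begin{itemize}
\item[i.] every free parallelogram is forward and not backward, both in $D$ and in $D^*$;
\item[ii.] every edge of $D$ is extendable;
\item[iii.] for every $y\in R$, there exist $y^-$ and $y^+$ in $R$ such that $y^-\to y\to y^+$;
\item[iv.] $D$ has no source and no sink.
\end{itemize}
\end{lemma}
\begin{proof}
According to theorem \ref{thm.1} and proposition \ref{pr.2}, a free parallelogram of $H^-\times I$ takes one of two forms. It can be $\Pi\times\{1\}$, where $\Pi$ is a free parallelogram of the chain triangulation of $\{0,1\}^3$. In that case it is oriented as in $H^+$, and it is forward and not backward. Otherwise, it is $(h_0,g_1\,|\,h_1,g_0)$, where $h\to g$ is a reversible edge of $H^-$. Then $g\to h$ in $H^+$, and in $D$ one has
$$
h_0\to g_0\to g_1\to h_1.
$$
Hence $g_0$ splits the diagonal and $h_1$ follows it. As $g\neq123$, such a parallelogram can only contain $c$ as its vertex $h_0$. Its edges at $c$ are then already directed away from $c$ in $D$, so it is oriented in the same way in $D^*$. This proves the first assertion.

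By proposition \ref{pr.2}, the edges of the form $\{h_0,g_0\}$ or $\{h_1,g_1\}$ are extendable. Consider an edge $h_0\to g_1$. If $h\neq g$, then $g_0$ and $h_1$ are common neighbors of its endpoints. The former precedes the edge when $h\to g$ in $H^+$, and the latter follows it when $g\to h$ in $H^+$. If $h=g$, pick $t$ such that $h\to t$ in $H^+$. When $h\to t$ in $H^-$, the vertex $t_1$ is adjacent to $h_0$ and follows $h_0\to h_1$. When $t\to h$ in $H^-$, the vertex $t_0$ is adjacent to $h_1$ and precedes $h_0\to h_1$. This proves the second assertion.

For any $h$, there is a vertex $t$ of the hexagon such that $h\to t$ in $H^+$. This gives the directed path $t_0\to h_0\to h_1\to t_1$ in $D$, and the fourth assertion follows. These paths also prove the third assertion, except for the existence of $y^-$ when $y=(123,1)$. In that case, one can take $y^-=(\emptyset,1)$.
\end{proof}

In particular, $D$ satisfies the second condition of corollary \ref{cor.1}. It remains to find a triangulation of a cube that satisfies the first one. To this end, consider the triangulation
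$$
K=D^*\times D^*
$$
of $\{0,1\}^8$, and denote $z=(c,c)$. This vertex is adjacent to all the other vertices of $K$. Whenever the vertices of $K$ are written as pairs, arrows between their coordinates refer to $D^*$, and $y^-$ and $y^+$ are as in lemma \ref{lem.3}. It is convenient to let $c^+$ be any element of $R$, so that $y\to y^+$ for every vertex $y$ of $D^*$.

\begin{lemma}\label{lem.4}
Every free parallelogram of $K$ is of the form $\bigl((x,y),(x',y')\,|\,(x,y'),(x',y)\bigr)$, where $x\to x'$ and $y\to y'$, and where $x$, $x'$, $y$, and $y'$ belong to $R$.
\end{lemma}
\begin{proof}
By lemma \ref{lem.3}, $D^*$ has no sink and its free parallelograms are forward and not backward. Hence only the first kind in theorem \ref{thm.1} can occur. Moreover, an edge $c\to y$ is split by $y^-$, so the endpoints of a reversible edge of $D^*$ belong to $R$.
\end{proof}

Three orientations of $K$ will be needed. The first one follows the rule by which Santos orients his sphere in \cite{San00b}, with $R$ in place of a directed triangle. Direct each edge of $K$ from $(x,y)$ to $(x',y')$, where $x\preceq x'$ and $y\preceq y'$, with the following exceptions: for all $x$ and $y$ in $R$, set
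$$
(x,y)\to(x,c)\quad\mbox{and}\quad(x,y)\to(c,y).
$$
Call the result $K^+$. Let $K^-$ be obtained from $K^+$ by reversing all the edges that do not contain $z$. The vertex $z$ is a source in both.

\begin{lemma}\label{lem.5}
Both $K^+$ and $K^-$ are rigid orientations of $K$ without a sink.
\end{lemma}
\begin{proof}
If $x$ and $y$ belong to $R$, then $(x,c)$ and $(c,y)$ are not adjacent. Hence, up to exchanging the two factors, a triangle that does not contain $z$ lies in $R\times(R\cup\{c\})$. On this set, $K^+$ is lexicographic: the edges whose endpoints have distinct first coordinates are directed according to these coordinates, and the others are directed as in $D$ with $c$ turned into a sink. It follows that $K^+$ is an orientation, and so is $K^-$.

Up to exchanging the two factors, the edges of $K^+$ that do not contain $z$ are listed in the following table, each with a vertex that splits it. In this table, $x$, $x'$, $y$, and $y'$ belong to $R$, with $x\to x'$ and $y\to y'$.
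$$
\begin{array}{l|l}
\mbox{edge} & \mbox{split by}\\
\hline
(x,y)\to(x',y') & (x',y)\\
(x,y)\to(x',y) & (x,c)\\
(x,y)\to(x,c) & (x,y^+)\\
(x,c)\to(x',y) & (x',y^-)\\
(x,c)\to(x',c) & (x',c^+)
\end{array}
$$
None of the splitting vertices is $z$, so they also split the corresponding edges of $K^-$.

Finally, a vertex $w\neq z$ has a coordinate $x$ in $R$. Replacing it by $x^-$ and by $x^+$ shows that, both in $K^+$ and in $K^-$, the vertex $w$ has an incoming edge and an outgoing edge that do not contain $z$. Hence $w$ is not a sink, and the edge $z\to w$ is split by the origin of that incoming edge.
\end{proof}

The triangulation $K^+$ does not yet satisfy the first condition of corollary \ref{cor.1}, because its free parallelograms are neither forward nor backward. They will be removed by a product formed with a third orientation $K^*$ of $K$. Start from the lexicographic orientation in which an edge $\{(x,y),(x',y')\}$ is directed from $(x,y)$ to $(x',y')$ when
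$$
x\to x',\quad\mbox{or}\quad x=x'\mbox{ and }y'\to y.
$$
Note that the second coordinate is reversed. Then $K^*$ is obtained by turning $z$ into a source.

\begin{lemma}\label{lem.6}
The following statements hold in $K^*$:
\begin{itemize}
\item[i.] each free parallelogram, written as in lemma \ref{lem.4}, satisfies
$$
(x,y')\to(x,y)\to(x',y')\to(x',y);
$$
\item[ii.] each reversible edge is of the form $(x,y')\to(x,y)$, where $y$ and $y'$ belong to $R$ and $y\to y'$.
\end{itemize}
\end{lemma}
\begin{proof}
The first assertion is immediate from the definition of $K^*$. For the second one, all the other edges must be split. An edge $z\to(x,y)$ is split by $(x,y^+)$. An edge $(x,y)\to(x,c)$, with $x$ and $y$ in $R$, is split by $(x,y^-)$. The remaining edges are of the form $(x,y)\to(x',y')$, where $x\to x'$, $y\preceq y'$, and $(x,y)\neq z$. Observe that $x'\in R$. If $x=c$, such an edge is split by $((x')^-,y)$. If $y=c$, it is split by $(x',(y')^+)$. If $x$ and $y$ both belong to $R$, it is split by $(x,c)$.
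\end{proof}

\section{The flip-graph of $\{0,1\}^d$ has isolated vertices}
\label{se.6}

Call an oriented triangulation $E$ {\it admissible} if it has a vertex $o$ such that $o\to e$ for every other vertex $e$, and if each of its free parallelograms is forward or backward, but not both. For instance, the segment $I$ is admissible.

\begin{lemma}\label{lem.7}
If $E$ is admissible, then $K^*\times E$ has a rigid orientation without a sink, in which every free parallelogram is forward or backward.
\end{lemma}
\begin{proof}
Orient $K^*\times E$ lexicographically as follows. An edge between $(w,e)$ and $(w',e')$, where $e\to e'$ in $E$, is directed from $(w',e')$ to $(w,e)$, that is, against the orientation of $E$. The copy of $K$ over $o$ is oriented as $K^+$. The copies of $K$ over the other vertices of $E$ are oriented as $K^-$. Denote the resulting oriented triangulation by $M$.

By lemma \ref{lem.5}, $M$ has no sink, and no edge within a copy of $K$ is reversible. Consider an edge $(w',e')\to(w,e)$ such that $e\to e'$ in $E$. Since $z$ is a source of $K^*$ adjacent to every other vertex, $(z,e)$ is adjacent to the whole copy of $K$ over $e'$. If $w\neq z$, then $(z,e)$ splits the edge, because $z$ is a source of $K^+$ and of $K^-$. If $w=z$, pick $w''$ such that $(w',e')\to(w'',e')$. Then $(w'',e')$ splits the edge. Hence $M$ is rigid.

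The free parallelograms of $M$ are now reviewed using theorem \ref{thm.1}, applied to the factors $K^*$ and $E$.

A parallelogram of the first kind is built from an edge $e\to e'$ of $E$ and a reversible edge $u\to v$ of $K^*$. In $M$, its diagonal is directed from $(v,e')$ to $(u,e)$. By lemma \ref{lem.6}, $u=(x,y')$ and $v=(x,y)$, where $y$ and $y'$ belong to $R$ and $y\to y'$. Therefore $v\to u$ in $K^+$, and $u\to v$ in $K^-$. As $e'\neq o$, it follows that $(u,e')\to(v,e')$ in $M$. The vertex $(u,e')$ precedes the diagonal, and the parallelogram is backward.

Now consider a parallelogram that arises from a free parallelogram $(u,v\,|\,p,q)$ of $K^*$. By lemma \ref{lem.6}, one can assume that $p\to u\to v\to q$ in $K^*$, with $u=(x,y)$ and $p=(x,y')$ as in that lemma. The second kind would require a vertex of $E$ that is both a source and a sink, which is impossible since every vertex has a neighbor. Hence the parallelogram is
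$$
\bigl((u,e),(v,e')\,|\,(p,e),(q,e')\bigr),
$$
where $e\to e'$ is not extendable in $E$. This forces $e=o$, as $o$ would otherwise precede that edge. In $M$, the diagonal is directed from $(v,e')$ to $(u,o)$. Since $u\to p$ in $K^+$, the vertex $(p,o)$ follows the diagonal, and the parallelogram is forward.

Finally, consider a parallelogram that arises from a free parallelogram $\Pi$ of $E$. As $\Pi$ is not both forward and backward, it is of the form $\{w\}\times\Pi$. In $M$, it is oriented as $\Pi$ with every edge reversed. It is therefore backward or forward, which completes the proof.
\end{proof}

Let $E$ be admissible, and let $M$ be the oriented triangulation built in this proof. Denote
$$
T(E)=M\times D.
$$
This is a flag unimodular triangulation, by proposition \ref{pr.1}. According to lemmas \ref{lem.3} and \ref{lem.7}, corollary \ref{cor.1} applies, so $T(E)$ has no free parallelogram. The main result follows.

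\begin{theorem}\label{thm.2}
If $\mathcal{A}$ is the vertex set of an order polytope of positive dimension, then $\mathcal{A}\times\{0,1\}^{12}$ has a flag unimodular triangulation in which no circuit is flippable. In particular, $\{0,1\}^d$ has such a triangulation for every $d\geq13$.
\end{theorem}
\begin{proof}
Let $k$ be the dimension of $\mathcal{A}$. Choose an injective map $\varphi:\{0,\ldots,k\}\to\mathbb{R}$ that is minimal at $0$, and whose values at even integers are all smaller than its values at odd integers. Let $E$ be the chain triangulation of $\mathcal{A}$, where an edge is directed from $u$ to $v$ when $\varphi(|u|)<\varphi(|v|)$. The empty ideal is a source adjacent to every other vertex. By lemma \ref{lem.2}, in a free parallelogram $(u,v\,|\,p,q)$, the sizes of $u$ and $v$ have one parity and those of $p$ and $q$ have the other. Hence $p$ and $q$ both precede the diagonal or both follow it, and $E$ is admissible.

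Up to the order of the coordinates, $T(E)$ is a triangulation of $\mathcal{A}\times\{0,1\}^{12}$. It has no free parallelogram, so by lemma \ref{lem.1} no circuit is flippable in it. The last statement is obtained by taking $\mathcal{A}=\{0,1\}^{d-12}$.
\end{proof}

There is much freedom in the choice of $E$. It is enough to show that, up to a factor polynomial in $d$ in the exponent, the cube has as many flag triangulations without flips as it has flag triangulations.

\begin{corollary}\label{cor.2}
The configuration $\{0,1\}^d$ has at most $2^{d3^d}$ flag triangulations. As $d$ grows, $2^{\Omega(3^d/d)}$ of them are isolated vertices of its flip-graph.
\end{corollary}
\begin{proof}
A flag triangulation is determined by its edges. Each edge is a diagonal of one of the $3^d$ non-empty faces of $[0,1]^d$, and each of these faces contributes at most one of its diagonals. This leaves at most $2^d$ possibilities for each face, which gives the upper bound.

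Let $k=d-12$ be large. Choose integers $0<i<j\leq k$ of the same parity such that $i$, $j-i$, and $k-j$ all differ from $k/3$ by at most $2$. Choose $\varphi$ as in the proof of theorem \ref{thm.2}, except that $\varphi(i)=\varphi(j)$. Direct the edges of the chain triangulation of $\{0,1\}^k$ according to $\varphi$, and direct arbitrarily the edges between a set of size $i$ and a set of size $j$. By Stirling's formula, the number of the latter edges is
$$
N=\frac{k!}{i!\,(j-i)!\,(k-j)!}=\Theta(3^k/k).
$$

The vertices of a triangle have three distinct sizes, on which $\varphi$ is not constant. Hence each of these $2^N$ choices is an orientation $E$, and it is admissible for the same reason as above. Finally, fix a vertex $w\neq z$ of $K$ and a vertex $y$ of $D$. The vertices $(z,e,y)$ and $(w,e',y)$ are adjacent in $T(E)$ if and only if $e\preceq e'$ in $E$. The $2^N$ triangulations $T(E)$ are therefore distinct.
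\end{proof}

These triangulations are also rigid in an algebraic sense. Given a point configuration $\mathcal{A}$ and a field $\Bbbk$, consider the polynomial ring $S=\Bbbk[X_a:a\in\mathcal{A}]$, where $X_a$ has degree $(a,1)$. The {\it toric Hilbert scheme} of $\mathcal{A}$ \cite{HS04,PS02} parametrizes the homogeneous ideals $J$ such that $S/J$ has dimension $1$ in every degree of the semigroup generated by the vectors $(a,1)$. One of its points is the toric ideal of $\mathcal{A}$, which defines the Segre embedding of $(\mathbb{P}^1)^d$ when $\mathcal{A}=\{0,1\}^d$. Its connectedness was related to flips by Maclagan and Thomas \cite{MT02}, and the first disconnected examples are due to Santos \cite{San05}. This scheme is of finite type over $\Bbbk$, and its tangent space at $J$ is the space of the $S$-linear maps $J\to S/J$ of degree zero \cite[Proposition 1.6]{HS04}.

\begin{corollary}\label{cor.3}
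For every admissible $E$, the Stanley--Reisner ideal of $T(E)$ is an isolated reduced point of the toric Hilbert scheme of its vertex set. In particular, the toric Hilbert scheme of $\{0,1\}^d$ has such a point for every $d\geq13$, and it has $2^{\Omega(3^d/d)}$ of them as $d$ grows.
\end{corollary}
\begin{proof}
Let $J$ be this ideal. It is generated by the monomials $X_pX_q$, where $p$ and $q$ are distinct and not adjacent. The monomials whose support is a face of $T(E)$ form a basis of $S/J$. As $T(E)$ is unimodular, exactly one of them has any given degree of the semigroup. Hence $J$ is a point of the toric Hilbert scheme.

Let $f:J\to S/J$ be an $S$-linear map of degree zero, and let $X_pX_q$ be a generator of $J$. The basis monomial of the same degree is $X_uX_v$, where $(u,v\,|\,p,q)$ is a parallelogram of $T(E)$. Thus $f(X_pX_q)=\alpha X_uX_v$ for some $\alpha\in\Bbbk$. This parallelogram is not free. Up to exchanging $p$ and $q$, there is therefore a vertex $w\notin\{p,q\}$, possibly equal to $u$ or $v$, such that $\{u,v,w\}$ is a face and $w$ is not adjacent to $p$. Then $X_wX_p\in J$ and
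$$
\alpha X_wX_uX_v=f(X_wX_pX_q)=X_q\,f(X_wX_p).
$$
The right-hand side is a combination of basis monomials divisible by $X_q$, while $X_wX_uX_v$ is a basis monomial that is not. Hence $\alpha=0$. It follows that the tangent space at $J$ is zero, and the local ring of the scheme at $J$ is $\Bbbk$.
\end{proof}

\section{Discussion}

By theorem \ref{thm.2}, from dimension $13$ on, the cube has triangulations that cannot be reached by a flip from any other triangulation. By corollary \ref{cor.2}, an enumeration based on flips would need a doubly exponential number of starting points, even if it only had to find the flag unimodular triangulations.

The flip-graphs of the cubes of dimensions $2$, $3$, and $4$ are connected \cite{Pou13}, so the smallest $d\geq2$ for which $\{0,1\}^d$ has a triangulation without flips lies between $5$ and $13$. Nothing is proven here about dimensions $5$ to $12$, and there is no reason to believe that $13$ is optimal. Nine of the thirteen dimensions are spent on the rigid factor $M$. According to corollary \ref{cor.1}, a triangulation of $\{0,1\}^m$ with the properties of $M$ would give a triangulation of $\{0,1\}^{m+4}$ without flips. It would therefore be interesting to know the smallest dimension in which a flag unimodular triangulation of the cube admits a rigid orientation. Lemma \ref{lem.5} shows that this dimension is at most $8$.

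\begin{thebibliography}{99}

\bibitem{deL96} J. A. De Loera, Nonregular triangulations of products of simplices, Discrete Comput. Geom. 15 (1996), 253--264.

\bibitem{DRS10} J. A. De Loera, J. Rambau, and F. Santos, Triangulations: Structures for Algorithms and Applications, Springer, 2010.

\bibitem{FS26a} O. Fujino and H. Sato, A disconnected flip graph for $31$ points in $\mathbb{R}^4$ via toric fivefolds, arXiv:2612.36749.

\bibitem{FS26b} O. Fujino and H. Sato, A disconnected flip graph for $24$ points in general position in $\mathbb{R}^4$, arXiv:2612.44865.

\bibitem{GKZ94} I. M. Gel'fand, M. M. Kapranov, and A. V. Zelevinsky, Discriminants, Resultants, and Multidimensional Determinants, Birkh\"auser, 1994.

\bibitem{HS04} M. Haiman and B. Sturmfels, Multigraded Hilbert schemes, J. Algebraic Geom. 13 (2004), 725--769.

\bibitem{Liu18} G. Liu, A zonotope and a product of two simplices with disconnected flip graphs, Discrete Comput. Geom. 59 (2018), 810--842.

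\bibitem{MT02} D. Maclagan and R. R. Thomas, Combinatorics of the toric Hilbert scheme, Discrete Comput. Geom. 27 (2002), 249--272.

\bibitem{PS02} I. Peeva and M. Stillman, Toric Hilbert schemes, Duke Math. J. 111 (2002), 419--449.

\bibitem{Pou13} L. Pournin, The flip-graph of the $4$-dimensional cube is connected, Discrete Comput. Geom. 49 (2013), 511--530.

\bibitem{San00a} F. Santos, A point set whose space of triangulations is disconnected, J. Amer. Math. Soc. 13 (2000), 611--637.

\bibitem{San00b} F. Santos, Triangulations with very few geometric bistellar neighbors, Discrete Comput. Geom. 23 (2000), 15--33.

\bibitem{San05} F. Santos, Non-connected toric Hilbert schemes, Math. Ann. 332 (2005), 645--665.

\bibitem{Sta86} R. P. Stanley, Two poset polytopes, Discrete Comput. Geom. 1 (1986), 9--23.

\end{thebibliography}

\end{document}
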